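\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\sd}{\mathsf d}
\newcommand{\sD}{\mathsf D}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\,\mathrm d}
\newcommand{\oN}{\overline N}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\lip}{lip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Asymptotic mass decomposition on $\CD(K,N)$ spaces]{Asymptotic mass decomposition for the isoperimetric problem on arbitrary $\CD(K,N)$ spaces}
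\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 49Q20, 49J45. Secondary: 53C23.}
\keywords{Isoperimetric problem, concentration-compactness, $\CD$ spaces, Heintze--Karcher inequality, L\'evy--Gromov inequality.}

\begin{document}

\begin{abstract}
We describe the minimizing sequences for the isoperimetric problem on every noncompact $\CD(K,N)$ space with $N<\infty$. The reference measure is arbitrary, the space may be non-Riemannian and branching, and no lower bound on the measure of unit balls is required. A minimizing sequence splits into isoperimetric regions of pointed limits of the space and a vanishing part, with no loss of volume or perimeter.

If unit balls have measure at least $v_0$, the vanishing part carries no mass, and the number of regions at volume $V$ is at most $\max\{1,2\sinh(\sqrt{(N-1)|K|})V/v_0\}$. This is optimal up to a factor depending only on $N$.

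The main tool is a Heintze--Karcher inequality proved without needle decomposition. It also gives the sharp differential inequality for the isoperimetric profile, and the L\'evy--Gromov inequality, with no non-branching assumption.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given a metric measure space $(X,\sd,\m)$ and $V\in(0,\m(X))$, the \emph{isoperimetric problem} asks for the sets of measure $V$ with the smallest perimeter $P$. The infimum is the \emph{isoperimetric profile} $I_X(V)$. A set of finite positive measure having least perimeter among sets of the same measure is an \emph{isoperimetric region}. When $X$ is not compact a minimizing sequence may lose mass at infinity, and the first task of the direct method is to say where this mass goes.

Ritor\'e and Rosales \cite{RR} split a minimizing sequence into a converging and a diverging part. Using concentration-compactness \cite{Lions}, Nardulli \cite{Nar} and then Antonelli, Fogagnolo and Pozzetta \cite{AFP} recovered the diverging part inside pointed limits of the ambient manifold. Our starting point is the theorem of Antonelli, Nardulli and Pozzetta \cite[Theorem 1.1]{ANP}, by which a minimizing sequence of bounded sets converges to finitely many isoperimetric regions lying in $X$ or in its limits at infinity. Besides the condition $\CD(K,N)$, that theorem has three hypotheses: the space is Riemannian, that is, $\RCD(K,N)$; the measure is $\mathcal H^N$; and unit balls have measure at least $v_0>0$. Under the same hypotheses the number of regions at infinity is at most $1+V/\eps$ for a non-explicit $\eps(K,N,v_0)>0$ \cite[Corollary 1.3]{ANP}, and there is no splitting if $K=0$ \cite{APPS}. The extension to $\RCD$ spaces with other reference measures is left open in \cite{ANP} and is expected in \cite{APPS}.

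Here we remove all three hypotheses. Without the third one, mass can spread out and leave no trace in any limit space. Let us call a sequence of sets $D_i$ \emph{vanishing} if $\sup_{x}\m(D_i\cap B_1(x))\to0$, and put
\[
I^v_X(W):=\inf\big\{\liminf_i P(D_i)\ :\ D_i\subset X\text{ is vanishing},\ \m(D_i)\to W\big\},
\]
so that $I_X^v(0)=0$. The remaining notions are recalled in Section~\ref{sec:prel}. Throughout the paper $K\in\R$, $N\in(1,\infty)$, and
\[
\theta:=\sqrt{(N-1)\max\{-K,0\}}.
\]

\begin{theorem}[Asymptotic mass decomposition]\label{thm:main}
Let $(X,\sd,\m)$ be a noncompact $\CD(K,N)$ space, with $K\le0$ and $N\ge2$. Let $\Omega_i\subset X$ be Borel sets with $\m(\Omega_i)\to V\in(0,\m(X))$ and $P(\Omega_i)\to I_X(V)$. Along a subsequence there are integers $0\le N_i\uparrow\oN\le\infty$, points $p_{i,1},\dots,p_{i,N_i}\in X$ and partitions
$\Omega_i=\Omega_i^v\sqcup\Omega_{i,1}\sqcup\dots\sqcup\Omega_{i,N_i}$
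with the following properties.
\begin{itemize}
\item $\sd(p_{i,j},p_{i,j'})\to\infty$ whenever $j\ne j'$.
\item For each $j$, the spaces $(X,\sd,\m,p_{i,j})$ have a pmGH limit $(X_j,\sd_j,\m_j,p_j)$, which is $\CD(K,N)$. The sets $\Omega_{i,j}$ converge in $L^1$-strong to an isoperimetric region $Z_j\subset X_j$, and $P(\Omega_{i,j})\to P(Z_j)$.
\item The sequence $\Omega_i^v$ is vanishing, $\m(\Omega_i^v)\to W$ and $P(\Omega_i^v)\to I_X^v(W)$, for some $W\ge0$.
\item Neither volume nor perimeter is lost:
\begin{equation}\label{eq:main}
V=W+\sum_{j=1}^{\oN}\m_j(Z_j),\qquad I_X(V)=I_X^v(W)+\sum_{j=1}^{\oN}P(Z_j).
\end{equation}
\end{itemize}
If $\inf_x\m(B_1(x))>0$, then $W=0$, $1\le\oN<\infty$, and each $Z_j$ is bounded up to a null set.
\end{theorem}

At most one of the sequences $p_{i,j}$ is bounded. For that one $X_j=X$, and $Z_j$ is the part of the mass that does not escape. Without a lower bound on unit balls, both $W>0$ and $\oN=\infty$ do occur, see Remark~\ref{rem:collapsed}. As in \cite{ANP}, the decomposition is deduced from a compactness statement in which minimality plays no role.

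\begin{theorem}[Generalized compactness]\label{thm:cpt}
Let $(X_i,\sd_i,\m_i)$ be $\CD(K,N)$ spaces and let $E_i\subset X_i$ satisfy $\sup_i(\m_i(E_i)+P(E_i))<\infty$. Along a subsequence there are integers $0\le N_i\uparrow\oN\le\infty$, points $p_{i,j}\in X_i$ and partitions $E_i=E_i^v\sqcup E_{i,1}\sqcup\dots\sqcup E_{i,N_i}$ such that:
\begin{itemize}
\item $\sd_i(p_{i,j},p_{i,j'})\to\infty$ for $j\neq j'$, and $(X_i,\sd_i,\m_i,p_{i,j})$ has a pmGH limit $(Y_j,\sd_{Y_j},\m_{Y_j},p_j)$;
\item $E_{i,j}$ converges in $L^1$-strong to a set $F_j\subset Y_j$ of finite positive measure, and $P(F_j)\le\liminf_iP(E_{i,j})$;
\item $E_i^v$ is vanishing, and
\begin{equation}\label{eq:cpt}
\m_i(E_i\setminus E_i^v)\to\sum_{j=1}^{\oN}\m_{Y_j}(F_j),\qquad P(E_i^v)+\sum_{j=1}^{N_i}P(E_{i,j})\le P(E_i)+o(1).
\end{equation}
\end{itemize}
If $\inf_i\inf_{x}\m_i(B_1(x))>0$, then $\m_i(E_i^v)\to0$.
\end{theorem}

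We next determine how the number of regions depends on $K$, $V$ and $v_0$.

\begin{theorem}[Number of regions]\label{thm:number}
In Theorem~\ref{thm:main}, suppose that $\m(B_1(x))\ge v_0>0$ for all $x$. If $\oN\ge2$, then $K<0$ and
\begin{equation}\label{eq:piece}
\frac{\theta\,v_0}{2\sinh\theta}\le P(Z_j)\le\theta\,\m_j(Z_j)\qquad\text{for every }j.
\end{equation}
Consequently
\[
\oN\le\max\Big\{1,\ 2\sinh(\theta)\frac{V}{v_0}\Big\}.
\]
Conversely, there is $c_N>0$ such that for all $K<0$, $v_0>0$ and $n\ge1$ one can find such a space, a volume $V$ and a minimizing sequence with $\oN=n=c_N\sinh(\theta)V/v_0$.
\end{theorem}

The proofs use the following result on the profile, which also needs nothing beyond the curvature-dimension condition.

\begin{theorem}\label{thm:profile}
Let $(X,\sd,\m)$ be a $\CD(K,N)$ space with more than one point. Then $I_X$ is locally Lipschitz on $(0,\m(X))$, and
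\begin{equation}\label{eq:BP}
-I_XI_X''\ge K+\frac{(I_X')^2}{N-1}
\end{equation}
holds in the viscosity sense on $\{I_X>0\}$. That is, a $C^2$ function touching $I_X$ from below at a point of this set satisfies \eqref{eq:BP} at that point. If $K\ge0$, then $I_X^{N/(N-1)}$ is concave.
\end{theorem}

Inequality \eqref{eq:BP} goes back to Bavard and Pansu \cite{BP} and Bayle \cite{Bayle} for closed manifolds. Antonelli, Pasqualetto, Pozzetta and Semola \cite{APPS} proved it under the three hypotheses above. In their introduction they ask whether it holds on (possibly essentially non-branching) $\CD(K,N)$ spaces, and Theorem~\ref{thm:profile} answers this affirmatively. It also shows that the continuity of $I_X$, assumed in \cite[Theorem 1.4]{ANP}, is automatic. In Corollary~\ref{cor:LG} we further obtain the L\'evy--Gromov--Milman inequality on all compact $\CD(K,N)$ spaces. Cavalletti and Mondino \cite{CM,CM2} proved it for essentially non-branching spaces. We do not treat $N=\infty$, and for $K<0$ we do not determine the best dimensional factor in Theorem~\ref{thm:number}.

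\medskip

Let us compare the method with the literature. The proof in \cite{ANP} depends on the deformation and regularity results of \cite{APP}, since extended to all $\RCD(K,N)$ spaces in \cite{APPV}. It also depends on the stability of the perimeter under convergence of $\RCD$ spaces \cite{AH,ABS}. Nobili, Renzi and Vitillaro \cite{NRV} proved this stability for $\CD(K,N)$ spaces of finite measure under non-branching assumptions. Such assumptions do not pass to limits, so the spaces $X_j$ force us to deal with branching, where needle decomposition is not available.

We replace these tools by one inequality of Heintze--Karcher type, Theorem~\ref{thm:HK}. To prove it we touch a set by the level sets of a $1$-Lipschitz function, in the spirit of \cite{CC,MS,APPS}. There are two new points. The function is found by maximizing an exponential functional. The Jacobian along a needle is replaced by the least expansion ratio among subsets of a given set, which Strassen's theorem converts into a transport plan. Several other ingredients are borrowed. The optimality of monotone couplings along rays, and the use of layers of varying thickness to pass from $N$ to $N-1$, come from \cite{Cav,CM}. The approximation of the perimeter by Minkowski contents comes from \cite{ADG}. Replacing a set by a nearby almost minimizer is a familiar penalization device, see \cite{CL}.

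\medskip
\textbf{Organization.} Section~\ref{sec:prel} collects definitions and standard tools. In Section~\ref{sec:HK} we prove the Heintze--Karcher inequality and deduce the stability of the perimeter and Theorem~\ref{thm:profile}. Theorems~\ref{thm:main}, \ref{thm:cpt} and \ref{thm:number} are proved in Section~\ref{sec:direct}. Section~\ref{sec:LG} contains the L\'evy--Gromov inequality.

\section{Preliminaries and auxiliary results}\label{sec:prel}

Metric measure spaces are complete and separable, and $\m$ is finite on bounded sets and has full support. Balls are open and all sets are Borel.

\subsection{$\CD$ spaces and their convergence}

Let $\sn$ solve
\begin{equation}\label{eq:jacobi}
\xi''+\tfrac K{N-1}\xi=0
\end{equation}
with $\sn(0)=0$ and $\sn'(0)=1$, and let $\sD\in(0,\infty]$ be its first positive zero. For $\alpha\in(0,1)$ set
\[
\tau^{(\alpha)}(l):=\alpha^{1/N}\Big(\frac{\sn(\alpha l)}{\sn(l)}\Big)^{1-1/N}\qquad\text{for }0<l<\sD,
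\]
with the value $\alpha$ at $l=0$ and $+\infty$ for $l\ge\sD$. We refer to \cite{Sturm,LV} for the $\CD(K,N)$ condition. It implies the following, see \cite[Definition 1.3]{Sturm}. For boundedly supported probability measures $\mu_0=\rho_0\m$ and $\mu_1=\rho_1\m$, there are a $W_2$-optimal coupling $\pi$ and a $W_2$-geodesic $\mu_\alpha$, with absolutely continuous part $\rho_\alpha\m$, such that
\begin{equation}\label{eq:CD}
\int\rho_\alpha^{1-\frac1N}\de\m\ge\int\Big[\tau^{(1-\alpha)}(\sd(x,y))\rho_0(x)^{-\frac1N}+\tau^{(\alpha)}(\sd(x,y))\rho_1(y)^{-\frac1N}\Big]\de\pi(x,y).
\end{equation}
A $\CD(K,N)$ space is proper and geodesic, and $\m$ is locally doubling with constants depending only on $K,N$ and the scale \cite[Section 2]{Sturm}. It follows that $\{\sd(\cdot,C)=t\}$ is null for every closed $C$ and $t>0$. Indeed, a ball of radius $r<t$ centered on this set contains a ball of radius $r/2$ disjoint from it, so the set has no density points. We use this fact without further mention.

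Pointed spaces $(X_i,\sd_i,\m_i,x_i)$ converge to $(Y,\sd_Y,\m_Y,y)$ in the \emph{pmGH sense} if they all embed isometrically in a proper space $\mathcal Z$ so that $x_i\to y$, $X_i\to Y$ locally in Hausdorff distance, and $\m_i\rightharpoonup\m_Y$ in duality with $C_c(\mathcal Z)$. Sets $E_i\subset X_i$ then converge to $F\subset Y$ \emph{in $L^1$-strong} if $\chi_{E_i}\m_i\rightharpoonup\chi_F\m_Y$ and $\m_i(E_i)\to\m_Y(F)<\infty$. A sequence of pointed $\CD(K,N)$ spaces with $\m_i(B_1(x_i))$ bounded away from $0$ and $\infty$ has a convergent subsequence, and the limit is $\CD(K,N)$; see \cite[Section 3]{Sturm}, \cite[Chapter 29]{Villani} and \cite{GMS}.

For $H\in\R$ let $\xi_H:=\sn'+\frac H{N-1}\sn$, and let $\ell_H\in(0,\infty]$ be its first positive zero. The function $H\mapsto\ell_H$ is nondecreasing and right-continuous. If $\ell_H<\infty$, then $\ell_H<\sD$ and $\xi_H<0$ on $(\ell_H,\sD)$. We put $J_H:=\xi_H^{N-1}$ on $[0,\ell_H)$ and $J_H:=0$ afterwards. On $[0,\ell_H)$ the function $\beta_H:=J_H'/J_H$ satisfies
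\begin{equation}\label{eq:riccati}
\beta_H(0)=H,\qquad\beta_H'=-K-\frac{\beta_H^2}{N-1},\qquad\text{and hence}\qquad\beta_H\le\max\{H,\theta\}.
\end{equation}

\subsection{Perimeter and Minkowski content}

The total variation of $f\in L^1_{\rm loc}$ is the infimum of $\liminf_n\int\lip f_n\de\m$ over locally Lipschitz $f_n\to f$ in $L^1_{\rm loc}$, where $\lip$ is the slope. The perimeter $P(E)$ is the total variation of $\chi_E$. It is lower semicontinuous in $L^1_{\rm loc}$, invariant under complements, and satisfies $P(E\cap F)+P(E\cup F)\le P(E)+P(F)$. By the coarea formula the total variation of $f$ equals $\int P(\{f>s\})\de s$. See \cite{Mir,ADG} for these facts.

Let $\sd_E$ be the distance from the support of $\m|_E$. For $r>0$ define
\[
E^r:=\{\sd_E<r\}=\{x:\m(E\cap B_r(x))>0\},\qquad M_r(E):=\frac{\m(E^r\setminus E)}r .
\]
If $\m(E_n\triangle E)\to0$, every point of $E^r$ lies in $E_n^r$ for large $n$. By Fatou's lemma, $M_r$ is lower semicontinuous for this convergence. The coarea formula for truncations of $\sd_E$ gives
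\begin{equation}\label{eq:coarea}
\int_a^bP(E^s)\de s\le\m(\{a<\sd_E<b\})\qquad\text{for }0\le a<b.
\end{equation}
Moreover, given $E$, $x$ and $R>0$, there is $r\in(R,R+1)$ with
\begin{equation}\label{eq:cut}
P(E\cap B_r(x))+P(E\setminus B_r(x))\le P(E)+2\m(E\cap B_{R+1}(x)\setminus B_R(x)).
\end{equation}
To see this, let $\zeta=\min\{1,(R+1-\sd(x,\cdot))_+\}$. By the Leibniz rule the right-hand side bounds the sum of the total variations of $\zeta\chi_E$ and $(1-\zeta)\chi_E$, and the coarea formula applies.

The next two lemmas are essentially known \cite{ADG,AH}. We prove them in the form we need.

\begin{lemma}\label{lem:mink}
Let $E$ be a set of finite perimeter in a $\CD(K,N)$ space, with $\m(E)>0$ and $\min\{\m(E),\m(X\setminus E)\}<\infty$. There are $r_n\downarrow0$ and open sets $F_n\subset E^{1/n}$, bounded if $\m(E)<\infty$, such that $\m(F_n\triangle E)\to0$ and $\limsup_nM_{r_n}(F_n)\le P(E)$.
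\end{lemma}

\begin{proof}
Fix a small $\eps>0$. Multiplying approximations of $\chi_E$, or of $\chi_{X\setminus E}$, by a cutoff, we find a Lipschitz $f:X\to[0,1]$ with $\|f-\chi_E\|_1\le\eps^2$ and $\int\lip f\le P(E)+\eps$. Outside some ball $B$ it equals $0$ if $\m(E)<\infty$, and $1$ otherwise. Set $g:=f\min\{1,(2-\sd_E/\eps)_+\}$. Then $g=0$ outside $E^{2\eps}$, $\|g-\chi_E\|_1\le\eps^2$, and $\int\lip g\le P(E)+2\eps$. We have
\[
\int_0^1M_r(\{g>s\})\de s=\int\frac{\sup_{B_r(x)}g-g(x)}r\de\m(x).
\]
For $r<1$ the integrands on the right are uniformly bounded. They vanish a.e.\ outside a fixed set of finite measure, namely a neighborhood of $B$, together with $X\setminus E$ in the second case. So the integral is at most $P(E)+3\eps$ for all small $r$. For some $s\in(\eps,1-\eps)$, the set $F=\{g>s\}$ then satisfies $M_r(F)\le(P(E)+3\eps)/(1-2\eps)$ and $\m(F\triangle E)\le\eps$.
\end{proof}

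\begin{lemma}\label{lem:recovery}
Let pointed $\CD(K,N)$ spaces $(X_i,x_i)$ converge to $Y$ in the pmGH sense. Let $F\subset Y$ have finite measure and perimeter, and let $\eps>0$. There are $R>0$ and $F_i\subset B_R(x_i)$ with $|\m_i(F_i)-\m_Y(F)|\le\eps$ and $P(F_i)\le P(F)+\eps$ for large $i$.
\end{lemma}

\begin{proof}
We may assume $\m_Y(F)>0$. Lemma~\ref{lem:mink} gives a nonempty bounded open $A\subset Y$ and $0<a<r$ with
\[
\m_Y(A\triangle F)+\m_Y(A^r\setminus A)<\eps,\qquad\m_Y(A^r\setminus A)<(r-a)(P(F)+\eps).
\]
Let $g$ be the distance from $A$ in $\mathcal Z$. By the coarea formula there is $s_i\in(a,r)$ such that $F_i:=X_i\cap\{g<s_i\}$ satisfies $(r-a)P(F_i)\le\m_i(\{a\le g\le r\})$. The claim follows because $\m_i\rightharpoonup\m_Y$ and the levels $\{g=a\}$, $\{g=r\}$ are $\m_Y$-null.
\end{proof}

\subsection{Two classical principles}

\emph{Ekeland's principle} \cite{Eke}. Let $\mathcal E$ be lower semicontinuous and bounded below on a complete metric space with distance $d$. Let $\mathcal E(z_0)<\infty$ and $c>0$. Then there is $z$ with $\mathcal E(z)+c\,d(z,z_0)\le\mathcal E(z_0)$ and $\mathcal E(z)\le\mathcal E(z')+c\,d(z,z')$ for all $z'$. We call $c$ the slope. We always apply this to classes of sets modulo null sets, with $d(A,B)=\m(A\triangle B)$.

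\emph{Strassen's theorem} \cite[Theorem 11]{Str}. Let $\mu,\nu$ be finite measures on compact metric spaces $T,T'$, and let $\Gamma\subset T\times T'$ be closed. If $\mu(S)\le\nu(\Gamma(S))$ for all compact $S\subset T$, then some measure on $\Gamma$ has first marginal $\mu$ and second marginal at most $\nu$. The usual statement has equal masses. One reduces to it by adding to $T$ an isolated point that carries the missing mass and is related to all of $T'$.

\section{Heintze--Karcher comparison on $\CD$ spaces}\label{sec:HK}

In this section $(X,\sd,\m)$ is any $\CD(K,N)$ space.

\begin{definition}\label{def:mc}
A set $E$ of finite perimeter has \emph{mean curvature at most} $H\in\R$ if for every $H'>H$ there is $\delta>0$ such that
\[
P(E)\le P(E\setminus T)+H'\m(T)\qquad\text{for all }T\subset E\text{ with }\m(T)\le\delta .
\]
\end{definition}

For example, if $E$ is an isoperimetric region and $I_X$ has derivative $H$ at $\m(E)$, then $E$ has mean curvature at most $H$, and $X\setminus E$ has mean curvature at most $-H$. The following is our version of the inequality of \cite{HK}.

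\begin{theorem}\label{thm:HK}
Let $E$ have mean curvature at most $H$, with $\m(E)>0$ and $\min\{\m(E),\m(X\setminus E)\}<\infty$. Then
\[
(\sd_E)_\sharp(\m|_{X\setminus E})=q(t)J_H(t)\de t
\]
for a nonincreasing function $q:[0,\infty)\to[0,P(E)]$. Moreover, for $t>0$,
\begin{align}
\m(E^t\setminus E)&\le P(E)\int_0^tJ_H(s)\de s,\label{eq:HKvol}\\
P(E^t)&\le P(E)+\int_{E^t\setminus E}\beta_H(\sd_E)\de\m\qquad\text{if }\m(X\setminus E^t)>0.\label{eq:HKper}
\end{align}
\end{theorem}

\subsection{Expansion along the rays of a Lipschitz function}

Fix a $1$-Lipschitz function $u:X\to\R$. For $t\ge0$, $\kappa\in\R$ and a compact set $S$, define
\[
\Gamma_{t,\kappa}:=\{(x,y):u(y)-u(x)=\sd(x,y)=t(1+\kappa u(x))\},\qquad S_{t,\kappa}:=\Gamma_{t,\kappa}(S),\qquad S_t:=S_{t,0}.
\]
Thus $S_t$ is reached from $S$ by following, for length $t$, geodesics on which $u$ grows at unit rate. These geodesics are allowed to branch and to merge. The sets $S_{t,\kappa}$ are compact, and $\{(t,y):y\in S_{t,\kappa}\}$ is closed.

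\begin{lemma}\label{lem:BM}
Let $t>0$ and $1+\kappa t>0$, and suppose that $l(x):=t(1+\kappa u(x))\in(0,\sD)$ on the compact set $S$. Let $\gamma$ be a probability measure on $\Gamma_{t,\kappa}\cap(S\times X)$ whose marginals satisfy $b_0\mu_0\le\m$ and $b_1\mu_1\le\m$, where $b_0,b_1\ge0$. Then, for $\alpha\in(0,1)$,
\[
\m(S_{\alpha t,\kappa})^{1/N}\ge\min_{x\in S}\Phi(l(x)),\qquad\Phi:=b_0^{1/N}\tau^{(1-\alpha)}+b_1^{1/N}\tau^{(\alpha)}.
\]
\end{lemma}

\begin{proof}
Put $c:=1+\kappa t$ and
\[
\Psi(x,y):=\sd(x,y)^2-(u(y)-u(x))^2+c^{-1}\big(u(y)-t-c\,u(x)\big)^2 .
\]
Then $\Psi\ge0$, and on $S\times X$ it vanishes exactly on $\Gamma_{t,\kappa}$. The terms in $u(x)u(y)$ cancel, so $\Psi-\sd^2$ is a function of $x$ plus a function of $y$. Hence every $W_2$-optimal coupling of $\mu_0,\mu_1$ is concentrated on $\Gamma_{t,\kappa}$. Every $\alpha$-intermediate point of $\mu_0,\mu_1$ for $W_2$ is therefore concentrated on $S_{\alpha t,\kappa}$.

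If $b_i>0$ let $\mu_i^n=\mu_i$. If $b_i=0$ let $\mu_i^n\rightharpoonup\mu_i$ be absolutely continuous with uniformly bounded supports. By \eqref{eq:CD} we have $\int(\rho^n_\alpha)^{1-1/N}\de\m\ge\int\Phi(\sd)\de\pi^n$, where terms with $b_i=0$ are omitted. All the $\mu^n_\alpha$ are supported in one ball $B$. Along a subsequence, $\pi^n$ converges to an optimal coupling and $\mu_\alpha^n$ to an $\alpha$-intermediate point of $\mu_0,\mu_1$. Since $\Phi$ is lower semicontinuous, $\liminf_n\int\Phi(\sd)\de\pi^n\ge\min_S\Phi(l)$. For open $U\supset S_{\alpha t,\kappa}$, H\"older's inequality gives
\[
\int(\rho^n_\alpha)^{1-1/N}\de\m\le\m(U)^{1/N}+\m(B)^{1/N}\mu_\alpha^n(X\setminus U)^{1-1/N},
\]
and the last term tends to $0$. Now take the infimum over $U$.
\end{proof}

Apply the lemma with $b_0=0$, with $\mu_1$ the normalized restriction of $\m$ to $S_{t,\kappa}$, and with $\gamma$ given by a Borel selection of starting points. Under the same assumptions on $t,\kappa,S$ we get
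\begin{equation}\label{eq:contract}
\m(S_{s,\kappa})\ge\min_{x\in S}\tau^{(s/t)}(l(x))^N\,\m(S_{t,\kappa})\qquad\text{for }0<s<t.
\end{equation}
The next statement is our substitute for the concavity of the density along a needle.

\begin{proposition}\label{prop:expand}
Let $0<s<t<\sD$ and $\Lambda\ge0$. Let $T$ be compact, with $\{x\}_t\ne\emptyset$ for all $x\in T$. If $\m(S_t)\ge\Lambda\m(S)$ for all compact $S\subset T$, then
\[
\m(T_s)\ge\Big(\frac{\sn(t-s)+\Lambda^{1/(N-1)}\sn(s)}{\sn(t)}\Big)^{N-1}\m(T).
\]
\end{proposition}

\begin{proof}
Assume $\m(T)>0$. Fix $\kappa>-1/t$ and a small $\eta>0$. Below, the constant $C$ and the errors $o(1)$ as $\eta\to0$ depend only on $K,N,s,t,\kappa$. In the first two steps we assume $|u|\le\eta^2$ on $T$.

\emph{Step 1.} We claim that, for compact $S\subset T$,
\begin{equation}\label{eq:stretch}
\begin{split}
\m(S_{t-\eta,\kappa})&\ge(1-o(1))(1+\kappa t)\,\m(S_t),\\
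\m(S_{s+2\eta,\kappa})&\le(1+o(1))(1+\kappa s)\,\m(S_s).
\end{split}
\end{equation}
Let $\bar t\in\{s,t\}$, and consider $r$ and $u(y)$ within $O(\eta)$ of $\bar t$. If $u(y)-u(x)=\sd(x,y)=l$, the equation $l=r(1+\kappa u(x))$ is equivalent to
\[
l=l_y(r):=\frac{r(1+\kappa u(y))}{1+\kappa r}.
\]
So $y\in S_{r,\kappa}$ if and only if $y\in S_{l_y(r)}$, and in that case $|l_y(r)-r|\le C\eta^2$. Also $l_y'(r)=(1+o(1))/(1+\kappa\bar t)$. Changing variable for each fixed $y$ and using Fubini's theorem, we find
\begin{align*}
\int_{t-\eta}^t\m(S_{r,\kappa})\de r&\ge(1-o(1))(1+\kappa t)\int_{t-\eta+C\eta^2}^{t-C\eta^2}\m(S_l)\de l,\\
\int_{s+\eta}^{s+2\eta}\m(S_{r,\kappa})\de r&\le(1+o(1))(1+\kappa s)\int_{s+\eta-C\eta^2}^{s+2\eta+C\eta^2}\m(S_l)\de l .
\end{align*}
By \eqref{eq:contract}, both $r\mapsto\m(S_{r,\kappa})$ and $l\mapsto\m(S_l)$ are nonincreasing up to a factor $1+o(1)$ within $O(\eta)$ of $\bar t$. This gives \eqref{eq:stretch}.

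\emph{Step 2.} By Step 1, $\m(S_{t-\eta,\kappa})\ge\Lambda'\m(S)$ for all compact $S\subset T$, where $\Lambda'=(1-o(1))(1+\kappa t)\Lambda$. Hence there is a probability measure on $\Gamma_{t-\eta,\kappa}$ with first marginal $\m|_T/\m(T)$, whose second marginal $\mu_1$ satisfies $\Lambda'\m(T)\mu_1\le\m$. For $\Lambda>0$ this is Strassen's theorem. For $\Lambda=0$ it follows by Borel selection, because $\{x\}_t\neq\emptyset$ and $(t-\eta)(1+\kappa u(x))\le t$ on $T$. Lemma~\ref{lem:BM} with $\alpha=(s+2\eta)/(t-\eta)$, and the second line of \eqref{eq:stretch}, now give
\begin{equation}\label{eq:kappa}
(1+\kappa s)\m(T_s)\ge(1-o(1))\Big[\tau^{(1-s/t)}(t)+\tau^{(s/t)}(t)\big((1+\kappa t)\Lambda\big)^{1/N}\Big]^N\m(T).
\end{equation}

\emph{Step 3.} Adding a constant to $u$ does not change the sets $S_l$. So \eqref{eq:kappa} holds whenever $u$ has oscillation at most $\eta^2$ on $T$. A general $T$ is covered, up to measure $\eta$, by the preimages under $u$ of finitely many disjoint compact intervals of length at most $\eta^2$. The corresponding parts of $T$ have disjoint images at distance $s$, since $u$ is shifted by exactly $s$. Summing and letting $\eta\to0$, we obtain \eqref{eq:kappa} for $T$ with no error term.

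Put $\vartheta=\frac{s(1+\kappa t)}{t(1+\kappa s)}$, $a=\frac{\sn(t-s)}{\sn(t)}$ and $b=\Lambda^{1/(N-1)}\frac{\sn(s)}{\sn(t)}$. The inequality reads
\[
\big(\m(T_s)/\m(T)\big)^{1/N}\ge(1-\vartheta)^{1/N}a^{1-1/N}+\vartheta^{1/N}b^{1-1/N}.
\]
As $\kappa$ ranges over $(-1/t,\infty)$, $\vartheta$ ranges over $(0,1)$. The supremum of the right-hand side is $(a+b)^{1-1/N}$.
\end{proof}

\subsection{A nonlocal comparison principle}

We first prove the analogue of Theorem~\ref{thm:HK} for the functional $M_r$.

\begin{proposition}\label{prop:nonlocal}
Let $\m(A)>0$, $H\in\R$ and $0<r<\ell_H$. Suppose that
\begin{equation}\label{eq:hall}
\m\big(A^r\setminus(A\setminus Q)^r\big)\le J_H(r)\,\m(Q)
\end{equation}
for all $Q\subset A$ of sufficiently small measure. Then $\sd_A\le\ell_H$, and the measure $\omega:=J_H^{-1}(\sd_A)_\sharp\m$ on $(0,\ell_H)$ satisfies
\begin{equation}\label{eq:shift}
\omega([a+h,b+h])\le\omega([a,b])\qquad\text{if }0<a<b,\quad h>0,\quad r<a+h,\quad b+h<\ell_H .
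\end{equation}
\end{proposition}

\begin{proof}
After removing a null set, $A\subset\{\sd_A=0\}$. Given $R\in(r,\sD)$, call a $1$-Lipschitz function $u$ \emph{admissible} if
\[
\max_{\{\sd_A=0\}}u=0\qquad\text{and}\qquad u=\max_{y\in C}\big(u(y)-\sd(\cdot,y)\big)\ \text{ for some compact }C\subset\{\sd_A\ge R\}.
\]
Then $u\le\sd_A$, the superlevel sets of $u$ are bounded, and $\{x\}_R\ne\emptyset$ for every $x\in A$.

\emph{Step 1: the least expansion ratio.} Let $u$ be admissible. For $\sigma>0$ the set $Q:=A\cap\{u>-\sigma\}$ has finite positive measure. This measure tends to $0$ with $\sigma$. Otherwise $A\cap\{u=0\}$ contains a compact $T$ of positive measure. By Proposition~\ref{prop:expand} with $\Lambda=0$, the uncountably many disjoint sets $T_s\subset\{u=s\}$, $0<s<R$, would all have positive measure.

Take $\sigma$ so small that \eqref{eq:hall} applies to $Q$, and define
\[
\Lambda:=\inf\{\m(T_R)/\m(T)\ :\ T\subset Q\text{ compact},\ \m(T)>0\}<\infty.
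\]
Let $\xi$ solve \eqref{eq:jacobi} with $\xi(0)=1$ and $\xi(R)=\Lambda^{1/(N-1)}$. It is positive on $[0,R)$, and Proposition~\ref{prop:expand} gives
\begin{equation}\label{eq:lower}
\m(T_s)\ge\xi(s)^{N-1}\m(T)\qquad\text{for compact }T\subset Q\text{ and }0<s<R.
\end{equation}
We have $T_r\subset\{\sd_A\le r\}\cap\{u>r-\sigma\}$, whereas $(A\setminus Q)^r\subset\{u<r-\sigma\}$. Thus $\m(T_r)\le J_H(r)\m(Q)$ by \eqref{eq:hall}. Letting $T$ exhaust $Q$, we get $\xi(r)\le\xi_H(r)$. Therefore
\begin{equation}\label{eq:xi}
\xi=\xi_H-c\,\sn\qquad\text{for some }c\ge0.
\end{equation}

In particular $\xi_H(R)\ge0$, so $R\le\ell_H$. If $\sd_A$ exceeded $\ell_H$ somewhere, there would be a point $y$ with $R:=\sd_A(y)\in(\ell_H,\sD)$, and $u=R-\sd(\cdot,y)$ would be admissible. This proves $\sd_A\le\ell_H$.

\emph{Step 2: choice of the function.} Write $\nu:=(\sd_A)_\sharp\m$. Fix $\rho,\eps,R$ with $0<\rho<\rho+\eps<R$, $r<R$ and $R+2\eps<\ell_H$. Suppose that $\lambda>0$ satisfies
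\begin{equation}\label{eq:lambda}
\nu([R,R+\eps])>\lambda\,\nu([\rho,\rho+\eps]).
\end{equation}
We want to bound $\lambda$ from above. The set $G:=\{\rho\le\sd_A\le\rho+\eps\}$ has finite measure, and there is a compact $C\subset\{R\le\sd_A\le R+\eps\}$ with $\m(C)>\lambda\m(G)$. Among $1$-Lipschitz functions $u\le\sd_A$, maximize
\[
\mathcal F(u):=\int(\chi_C-\lambda\chi_G)\,e^{u-\sd_A}\de\m .
\]
The supremum is positive, since $\mathcal F(\sd_A)>0$. A maximizing sequence subconverges locally uniformly, either to a competitor or to $-\infty$. By dominated convergence the second case is impossible, and a maximizer $u$ exists.

Replacing $u$ by $\max_{y\in C}(u(y)-\sd(\cdot,y))$ leaves it unchanged on $C$ and does not increase it elsewhere, so it is still a maximizer. Its maximum on $\{\sd_A=0\}$ is then attained. This maximum is $0$, since otherwise adding a positive constant would increase $\mathcal F$. Hence $u$ is admissible. Let $\sigma\in(0,\eps)$ be small, and let $Q,\Lambda,\xi$ be as in Step 1.

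\emph{Step 3: first variation.} Let $T\subset Q$ be compact and let $S=T\cap\{u=z\}$ be nonempty. The function $g:=z+\sd(\cdot,S)$ satisfies $g\ge u$, with equality exactly on $S^+:=\bigcup_{t\ge0}S_t$. For $\eta>0$ the function $\min\{u,g-\eta\}$ is a competitor. By dominated convergence,
\[
0\le\lim_{\eta\downarrow0}\frac{\mathcal F(u)-\mathcal F(\min\{u,g-\eta\})}\eta=\int_{S^+}(\chi_C-\lambda\chi_G)\,e^{u-\sd_A}\de\m .
\]
On $S_t$ we have $t-\sigma<u\le\sd_A\le t$. It follows that
\[
\m\Big(\bigcup_{R\le t\le R+\eps+\sigma}S_t\Big)\ge\lambda e^{-\sigma}\,\m\Big(\bigcup_{\rho+\sigma\le t\le\rho+\eps}S_t\Big).
\]
Now $y\in S_t$ if and only if $y\in T_t$ and $t=u(y)-z$. Integrating in $z$ and using Fubini's theorem, we obtain
\begin{equation}\label{eq:EL}
\int_R^{R+\eps+\sigma}\m(T_t)\de t\ge\lambda e^{-\sigma}\int_{\rho+\sigma}^{\rho+\eps}\m(T_t)\de t .
\end{equation}

\emph{Step 4: conclusion.} By \eqref{eq:contract}, $\m(T_t)\le C_\eps\m(T_R)$ for $R\le t\le R+2\eps$, where $C_\eps\to1$ as $\eps\to0$, locally uniformly in $R$. Insert this and \eqref{eq:lower} in \eqref{eq:EL}, divide by $\m(T)$, and take the infimum over $T$. We get
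\[
(\eps+\sigma)C_\eps\Lambda\ge\lambda e^{-\sigma}\int_{\rho+\sigma}^{\rho+\eps}\xi^{N-1}\de t .
\]
In particular $\Lambda>0$. Since $(\sn/\xi_H)'=\xi_H^{-2}>0$, \eqref{eq:xi} shows that $\xi/\xi_H$ is nonincreasing. Hence $\xi^{N-1}\ge\Lambda J_H/J_H(R)$ on $[0,R]$. We cancel $\Lambda$ and let $\sigma\to0$, obtaining
\[
\lambda\le\lambda^*:=C_\eps J_H(R)\Big(\frac1\eps\int_\rho^{\rho+\eps}J_H\de t\Big)^{-1}.
\]
As $\lambda$ was any number satisfying \eqref{eq:lambda}, we have $\nu([R,R+\eps])\le\lambda^*\nu([\rho,\rho+\eps])$. Thus $\omega([R,R+\eps])\le(1+o(1))\,\omega([\rho,\rho+\eps])$ as $\eps\to0$, locally uniformly in $\rho$ and $R$. The measure $\omega$ has no atoms. Dividing $[a,b]$ into intervals of length $\eps$, taking $R=\rho+h$ and summing gives \eqref{eq:shift}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HK}]
Fix $H<H_0<H_1<H_2<H'$. Let $\delta$ correspond to $H_0$ in Definition~\ref{def:mc}, and let $F_n,r_n$ be given by Lemma~\ref{lem:mink}.

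\emph{Step 1.} On the complete space of sets $A\subset F_n$ with $\m(F_n\setminus A)\le\delta/2$, consider
\[
\mathcal E_n(A):=M_{r_n}(A)+H_1\m(F_n\setminus A).
\]
Let $A_n$ be given by Ekeland's principle, started at $F_n$ with slope $H_2-H_1$. Then $\mathcal E_n(A_n)\le P(E)+o(1)$, so $M_{r_n}(A_n)$ is bounded. By \eqref{eq:coarea} there is $s_n\in(0,r_n)$ such that $G_n:=A_n^{s_n}$ satisfies $P(G_n)\le M_{r_n}(A_n)$. Moreover $\m(G_n\triangle A_n)\to0$. Hence $\m(G_n\setminus E)\to0$, and $\m(E\setminus G_n)=\m(F_n\setminus A_n)+o(1)\le\delta$ for large $n$. Apply Definition~\ref{def:mc} to $G_n\cap E$ and lower semicontinuity to $G_n\cup E$. This gives
\[
M_{r_n}(A_n)\ge P(G_n\cap E)+P(G_n\cup E)-P(E)\ge P(E)-H_0\m(F_n\setminus A_n)-o(1).
\]
Therefore $(H_1-H_0)\m(F_n\setminus A_n)\le o(1)$. We conclude that
\[
\m(A_n\triangle E)\to0,\qquad M_{r_n}(A_n)\le P(E)+o(1).
\]
Since $A_n\subset E^{1/n}$, we also have $\sd_{A_n}\to\sd_E$ pointwise.

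For large $n$ and $Q\subset A_n$ with $\m(Q)\le\delta/4$, the set $A_n\setminus Q$ is a competitor. So $M_{r_n}(A_n)\le M_{r_n}(A_n\setminus Q)+H_2\m(Q)$, which is the first inequality in
\[
\m\big(A_n^{r_n}\setminus(A_n\setminus Q)^{r_n}\big)\le(1+H_2r_n)\m(Q)\le J_{H'}(r_n)\m(Q).
\]
The second holds for large $n$. Thus Proposition~\ref{prop:nonlocal} applies to $A_n$ with $H'$.

\emph{Step 2.} It follows that $\sd_E\le\ell_{H'}$. On $[0,\ell_{H'})$ define
\[
\omega_n:=J_{H'}^{-1}(\sd_{A_n})_\sharp(\m|_{X\setminus A_n}),\qquad\omega:=J_{H'}^{-1}(\sd_E)_\sharp(\m|_{X\setminus E}).
\]
We have $\omega_n([0,r_n])\le(P(E)+o(1))r_n$. By \eqref{eq:shift} with $a\downarrow0$, the same bound holds for each interval $(kr_n,(k+1)r_n]\subset(0,\ell_{H'})$. Hence $\limsup_n\omega_n([0,t))\le P(E)t$ for $t<\ell_{H'}$, and Fatou's lemma gives
\begin{equation}\label{eq:omega}
\omega([0,t))\le P(E)\,t .
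\end{equation}
In particular $E^t\setminus E$ has finite measure for these $t$. Since $\sd_{A_n}\ge\sd_E-1/n$, dominated convergence shows that $\omega_n\rightharpoonup\omega$ on $(0,\ell_{H'})$. By \eqref{eq:shift}, the distributional derivative of $\omega$ is nonpositive there.

Now let $H'\downarrow H$. We get $\sd_E\le\ell_H$, and the measure $J_H^{-1}(\sd_E)_\sharp(\m|_{X\setminus E})$ satisfies \eqref{eq:omega} and has nonpositive derivative on $(0,\ell_H)$. So it has no atom at $0$, and it has a nonincreasing density $q\le P(E)$. As $\{\sd_E=\ell_H\}$ is null, the first assertion and \eqref{eq:HKvol} follow.

Take $q$ right-continuous. If $\m(X\setminus E^t)>0$, then $t<\ell_H$. Applying \eqref{eq:coarea} on $(t,t+\eps)$ and lower semicontinuity, we get $P(E^t)\le q(t)J_H(t)$. Since $q$ is nonincreasing, $q(t)J_H(t)\le P(E)+\int_0^tqJ_H'\de s$. This is \eqref{eq:HKper}.
\end{proof}

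\subsection{Stability of the perimeter}

Theorem~\ref{thm:HK} can be applied to a small perturbation of any set of finite measure and perimeter.

\begin{lemma}\label{lem:reg}
Let $E$ have finite measure and perimeter, and let $L>\theta$. There is a set $F$ such that $F$ and $X\setminus F$ have mean curvature at most $L$, and
\[
P(F)+L\,\m(F\triangle E)\le P(E),\qquad\m(F^t\setminus F)\le P(E)\frac{e^{Lt}-1}L\quad\text{for all }t>0.
\]
\end{lemma}

\begin{proof}
Apply Ekeland's principle to $P$ on sets of finite measure, started at $E$ with slope $L$. This gives everything but the last inequality. That one is trivial if $F$ is null. Otherwise it follows from \eqref{eq:HKvol}, since $J_L(s)\le e^{Ls}$ by \eqref{eq:riccati}.
\end{proof}

\begin{proposition}\label{prop:stab}
Let $(X_i,\sd_i,\m_i,x_i)$ be pointed $\CD(K,N)$ spaces, and let $E_i\subset X_i$ satisfy $\m_i(E_i)+P(E_i)\le C$.
\begin{enumerate}
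\item If $X_i\to Y$ in the pmGH sense and $\chi_{E_i}\m_i\rightharpoonup\mu$, then $\mu=\chi_E\m_Y$ for a set $E\subset Y$ with $P(E)\le\liminf_iP(E_i)$.
\item If $\m_i(B_1(x_i))\to\infty$, then $\m_i(E_i\cap B_1(x_i))\to0$.
\item If $E_i$ is vanishing and all unit balls have measure at least $v_0>0$, then $\m_i(E_i)\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $L>\theta$ and let $F_i$ be given by Lemma~\ref{lem:reg}. Let $A_i$ be the support of $\m_i|_{F_i}$. We have $\m_i(E_i\triangle F_i)\le C/L$, and $\m_i(F_i^2)\le C_L$ with $C_L$ independent of $i$.

(1) Write $\mu=f\m_Y$. Pass to a subsequence along which $P(E_i)$ tends to its lower limit $\overline P$, $\chi_{F_i}\m_i\rightharpoonup g\m_Y$, and $A_i$ converges in the Kuratowski sense to a closed, possibly empty, set $A\subset Y$. Then $0\le g\le\chi_A$ and $\|f-g\|_1\le C/L$. If $\phi\in C_c(\mathcal Z)$ is supported in $\{\sd(\cdot,A)<t\}$, then $\phi|_{X_i}$ is supported in $F_i^t$ for large $i$. Testing with such functions, we get
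\[
\int_{\{\sd(\cdot,A)<t\}}(1-g)\de\m_Y\le\overline P\,\frac{e^{Lt}-1}L .
\]
Letting $t\to0$ shows first that $g=\chi_A$, and then that $\limsup_{t\to0}M_t(A)\le\overline P$. By \eqref{eq:coarea} and lower semicontinuity, $P(A)\le\overline P$. As $L\to\infty$, we see that $f$ is an $L^1$ limit of characteristic functions of sets with perimeter at most $\overline P$. This proves (1).

(2) If $\m_i(F_i\cap B_1(x_i))>0$, then $B_1(x_i)\subset F_i^2$, which fails for large $i$. Hence $\limsup_i\m_i(E_i\cap B_1(x_i))\le C/L$, and $L$ is arbitrary.

(3) Take a maximal $1$-separated subset of $A_i$. The balls of radius $1/2$ about its points are disjoint, lie in $F_i^2$, and have measure at least $c(K,N)v_0$. So $A_i$ is covered by a number of unit balls that is bounded independently of $i$. Thus $\limsup_i\m_i(E_i)\le C/L$, and again $L$ is arbitrary.
\end{proof}

\subsection{The isoperimetric profile}

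\begin{proof}[Proof of Theorem~\ref{thm:profile}]
\emph{Step 1.} Let $v,w\in(0,\m(X))$, and let $E$ have measure $w$ and finite perimeter. Take $L>\max\{\theta,P(E)/\min\{w,\m(X)-w\}\}$. The set $F$ of Lemma~\ref{lem:reg} and its complement both have positive measure. By Theorem~\ref{thm:HK}, the measures of $F^t$ and of $X\setminus(X\setminus F)^t$ vary continuously from $\m(F)$ to $\m(X)$ and to $0$, respectively. So one of these sets, or $F$ itself, has measure $v$. By \eqref{eq:HKper} and \eqref{eq:riccati},
\[
I_X(v)\le P(F)+L|v-\m(F)|\le P(E)+L|v-w|.
\]
Choosing for $E$ a small ball of finite perimeter shows that $I_X$ is locally bounded. Optimizing in $E$ and $L$ gives
\begin{equation}\label{eq:Lip}
I_X(v)\le I_X(w)+\max\Big\{\theta,\frac{I_X(w)}{\min\{w,\m(X)-w\}}\Big\}|v-w| .
\end{equation}
Hence $I_X$ is locally Lipschitz.

\emph{Step 2.} Let $\varphi\in C^2$ satisfy $0<\varphi\le I_X$ on $[V-\delta,V+\delta]\subset(0,\m(X))$ and $\varphi(V)=I_X(V)=:p$. Put $H:=\varphi'(V)$. The functional $P(E)-\varphi(\m(E))$ is nonnegative on the sets with $|\m(E)-V|\le\delta$. Apply Ekeland's principle to it with slope $1/n$, starting at a set of measure $V$ and perimeter at most $p+1/n^2$. We obtain sets $E_n$ with $V_n:=\m(E_n)\to V$ and $P(E_n)\to p$. For large $n$ they have mean curvature at most $H_n:=\varphi'(V_n)+1/n$.

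By Theorem~\ref{thm:HK}, $v_n(t):=\m(E_n^t)$ is absolutely continuous, $v_n(0+)=V_n$, and $v_n(t)\le V_n+P(E_n)\int_0^tJ_{H_n}$. On a small interval independent of $n$, \eqref{eq:coarea} gives $v_n'(t)\ge P(E_n^t)\ge\varphi(v_n(t))$ a.e. Hence $\int_{V_n}^{v_n(t)}\de v/\varphi(v)\ge t$. Let $n\to\infty$ and set $w(t):=V+p\int_0^tJ_H$. We get $\int_V^{w(t)}\de v/\varphi(v)\ge t$, that is,
\[
\int_0^t\frac{pJ_H-\varphi(w)}{\varphi(w)}\de s\ge0\qquad\text{for small }t>0.
\]
The numerator and its first derivative vanish at $0$, so its second derivative at $0$ is nonnegative. Since $J_H''(0)=H^2-K-H^2/(N-1)$, this reads
\[
p\Big(H^2-K-\frac{H^2}{N-1}\Big)-p^2\varphi''(V)-pH^2\ge0,
\]
which is \eqref{eq:BP}.

If $K\ge0$, then $\theta=0$, and \eqref{eq:Lip} shows that $I_X$ is either identically zero or everywhere positive. In the second case \eqref{eq:BP} gives $(I_X^{N/(N-1)})''\le0$ in the viscosity sense. For a continuous function this is concavity.
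\end{proof}

For the same reason, \eqref{eq:BP} implies that $I_X$ is locally semiconcave on $\{I_X>0\}$, for every $K$.

\section{The direct method on $\CD$ spaces}\label{sec:direct}

We first check that sets in limit spaces, together with a vanishing sequence, cannot do better than sets in $X$. Compare \cite[Proposition 4.1]{ANP}.

\begin{proposition}\label{prop:compare}
Let $(X,\sd,\m)$ be a $\CD(K,N)$ space. For $j$ in an at most countable set, let $(X,\sd,\m,p_{i,j})\to(X_j,\sd_j,\m_j,p_j)$, with $\sd(p_{i,j},p_{i,j'})\to\infty$ for $j\neq j'$. If $F_j\subset X_j$, $W\ge0$ and $V:=W+\sum_j\m_j(F_j)\in(0,\m(X))$, then
\[
I_X(V)\le I_X^v(W)+\sum_jP(F_j).
\]
\end{proposition}

\begin{proof}
Assume that the right-hand side is finite, and fix $\eps>0$. Take a vanishing sequence $D_i$ with $\m(D_i)\to W$ and $P(D_i)\le I_X^v(W)+\eps$. Keep finitely many indices $j$, so that the discarded sets $F_j$ have total measure less than $\eps$. For the remaining ones, Lemma~\ref{lem:recovery} gives sets $F_{i,j}\subset B_R(p_{i,j})$, with total errors at most $\eps$ in measure and in perimeter. They are disjoint for large $i$. Also $\m(D_i\cap F_{i,j})\to0$, since a ball of radius $R$ is covered by a bounded number of unit balls. So, for large $i$, the set $D_i\cup\bigcup_jF_{i,j}$ has measure within $3\eps$ of $V$ and perimeter at most $I_X^v(W)+\sum_jP(F_j)+2\eps$. We conclude by the continuity of $I_X$.
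\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:cpt}]
\emph{Step 1: the points.} Suppose that $p_{i,1},\dots,p_{i,j-1}$ have been chosen along a subsequence. Consider the numbers $a$ for which, along a further subsequence, there are points $q_i\in X_i$ with
\[
\m_i(E_i\cap B_1(q_i))\ge a,\qquad\sd_i(q_i,p_{i,j'})\to\infty\quad\text{for all }j'<j.
\]
Let $a_j$ be their supremum, or $0$ if there are none. If $a_j=0$, stop and set $\oN=j-1$. Otherwise pass to such a subsequence for $a=a_j/2$, and put $p_{i,j}=q_i$. If the process never stops, set $\oN=\infty$ and take a diagonal subsequence. In that case $\sum_ja_j\le2\sup_i\m_i(E_i)$, so $a_j\to0$.

For each chosen $j$, the measures $\m_i(B_1(p_{i,j}))$ are at least $a_j/2$. They are bounded above by Proposition~\ref{prop:stab}(2). A further diagonal argument gives the limits $Y_j$. By Proposition~\ref{prop:stab}(1), it also gives sets $F_j\subset Y_j$ with $\chi_{E_i}\m_i\rightharpoonup\chi_{F_j}\m_{Y_j}$. These have finite measure, at least $a_j/2$.

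\emph{Step 2: the partition.} Let $N_n:=\min\{n,\oN\}$. Choose $R_n\ge n$ with $\sum_{j\le N_n}\m_{Y_j}(F_j\setminus B_{R_n}(p_j))<1/n$. Then choose $i=i_n>i_{n-1}$ so large that the balls $B_{R_n+1}(p_{i,j})$, $j\le N_n$, are disjoint and
\[
\sum_{j\le N_n}\big|\m_i(E_i\cap B_R(p_{i,j}))-\m_{Y_j}(F_j)\big|<\frac1n\qquad\text{for }R\in\{R_n,R_n+1\}.
\]
Relabel so that $i_n=n$. The annuli between these two radii contain less than $2/i$ of the measure of $E_i$ in total. Apply \eqref{eq:cut} successively around $p_{i,1},\dots,p_{i,N_i}$. We obtain sets $E_{i,j}=E_i\cap B_{r_{i,j}}(p_{i,j})$, with $r_{i,j}\in(R_i,R_i+1)$, and a remainder $E_i^v$. Their perimeters sum to at most $P(E_i)+4/i$. This proves \eqref{eq:cpt} and the $L^1$-strong convergence $E_{i,j}\to F_j$. The bound on $P(F_j)$ is Proposition~\ref{prop:stab}(1).

\emph{Step 3: the remainder.} Suppose that $\m_i(E_i^v\cap B_1(q_i))\ge a>0$ along a subsequence. Then $\sd_i(q_i,p_{i,j})\ge R_i-1\to\infty$ for each $j$. So $a\le a_j$ for every $a_j$ defined in Step 1, which is impossible. Hence $E_i^v$ is vanishing. The last assertion is Proposition~\ref{prop:stab}(3).
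\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:cpt} to $\Omega_i\subset X$, and call the limit sets $Z_j\subset X_j$. Then $\m(\Omega_i^v)\to W:=V-\sum_j\m_j(Z_j)$. By \eqref{eq:cpt}, Fatou's lemma and Proposition~\ref{prop:compare},
\[
I_X(V)\ge\liminf_iP(\Omega_i^v)+\sum_j\liminf_iP(\Omega_{i,j})\ge I_X^v(W)+\sum_jP(Z_j)\ge I_X(V).
\]
This proves \eqref{eq:main}. The same chain holds along every subsequence, so $P(\Omega_i^v)\to I_X^v(W)$ and $P(\Omega_{i,j})\to P(Z_j)$. Using Proposition~\ref{prop:compare} once more, we get
\begin{equation}\label{eq:joint}
\sum_jP(Z_j)\le\sum_jP(F_j)\qquad\text{whenever }F_j\subset X_j\text{ and }\sum_j\m_j(F_j)=\sum_j\m_j(Z_j).
\end{equation}
In particular each $Z_j$ is an isoperimetric region.

Assume now that $\m(B_1(x))\ge v_0>0$ for all $x$. Then $W=0$ by Theorem~\ref{thm:cpt}, so $\oN\ge1$. Each $X_j$ is noncompact and its unit balls have measure at least $v_0$, so $\m_j(X_j)=\infty$. Since $I_{X_j}$ is locally Lipschitz, $Z_j$ has mean curvature at most some finite number. By \eqref{eq:HKvol},
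\begin{equation}\label{eq:pos}
P(Z_j)>0\qquad\text{and}\qquad\m_j(Z_j^1)<\infty,
\end{equation}
where $Z_j^1=\{\sd_{Z_j}<1\}$. Thus $Z_j^1$ cannot contain infinitely many disjoint unit balls, and the support of $\m_j|_{Z_j}$ is bounded. The finiteness of $\oN$ is proved next.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:number}]
Suppose that $\oN\ge2$, and write $v_j=\m_j(Z_j)$ for $j\ge1$. By relabeling, it suffices to prove \eqref{eq:piece} for $j=1$.

\emph{Step 1: the mean curvature.} By \eqref{eq:joint}, the function $s\mapsto I_{X_1}(v_1+s)+I_{X_2}(v_2-s)$ has a minimum at $0$. Both summands are semiconcave near $0$, by \eqref{eq:pos} and Theorem~\ref{thm:profile}. So both are differentiable at $0$, and $I_{X_1}'(v_1)=I_{X_2}'(v_2)=:H$. Hence $Z_1$ and $Z_2$ have mean curvature at most $H$, and their complements at most $-H$.

We claim that $|H|\le\theta$. Otherwise \eqref{eq:riccati} shows that $\beta_H$ and $\beta_{-H}$ are strictly decreasing. Fix $s\in(0,v_2)$, and apply \eqref{eq:HKper} to $Z_1$ and to $X_2\setminus Z_2$. We find sets of measure $v_1+s$ and $v_2-s$, with perimeters strictly less than $P(Z_1)+Hs$ and $P(Z_2)-Hs$. This contradicts \eqref{eq:joint}.

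\emph{Step 2: the two bounds.} Choose $t$ with $\m_2(Z_2^t)=v_1+v_2$. By \eqref{eq:HKper} and \eqref{eq:riccati}, $P(Z_2^t)\le P(Z_2)+\theta v_1$. Replacing the pair $Z_1,Z_2$ by $\emptyset,Z_2^t$ in \eqref{eq:joint} gives $P(Z_1)\le\theta v_1$. In particular $\theta>0$.

Since $X_1$ is connected, there is a point $x$ with $\sd_{Z_1}(x)=\sd_{X_1\setminus Z_1}(x)=0$. For $N\ge2$ the function $H\mapsto J_H(t)+J_{-H}(t)$ is even and convex on $[-\theta,\theta]$, and $J_{\pm\theta}(t)=e^{\pm\theta t}$. Applying \eqref{eq:HKvol} to $Z_1$ and to its complement, we get
\[
v_0\le\m_1(B_1(x))\le P(Z_1)\int_0^1(J_H+J_{-H})\de t\le P(Z_1)\,\frac{2\sinh\theta}\theta .
\]
This proves \eqref{eq:piece}. Every region therefore has measure at least $v_0/(2\sinh\theta)$, and the bound on $\oN$ follows.

\emph{Step 3: optimality.} Let $K<0$, $k:=\theta/(N-1)$, and $h_0(x):=\cosh^{N-1}(k|x|-1)$ for $x\in\R$. For $a<b$ consider the ratio
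\[
\frac{h_0(a)+h_0(b)}{\int_a^bh_0\de x}.
\]
It is less than $k\le\theta$ for $[a,b]=[-1/k,1/k]$. Its lower limit as $|a|+|b|\to\infty$ is at least $\theta$, because $h_0(x)/\int_0^xh_0\to\theta$ as $x\to\infty$. It blows up when the interval shrinks to a point. So it attains a minimum $c$ on some interval $C$. By scaling, we can choose $C$ with $\int_Ch_0=w_N/k$, where $w_N$ depends only on $N$.

Put $V=nw_N/k$. Choose $l>2+1/k$ with $C\subset(-l,l)$ and $h_0(l-1)>\max\{V,cV\}$. Let $h$ be the $2l$-periodic function equal to $h_0$ on $[-l,l]$. The function $f=h^{1/(N-1)}$ solves $f''=k^2f$ outside $l\mathbb Z$ and has concave corners on $l\mathbb Z$. Thus $f''+\frac K{N-1}f\le0$ in distributions, and $(\R,|\cdot|,h\de x)$ is $\CD(K,N)$ by \cite[Appendix A]{CMi}.

Up to a null set, a set of measure $V$ and finite perimeter is a finite union of separated bounded intervals. Its perimeter is the sum of the values of $h$ at their endpoints. Suppose that one of the intervals contains an odd multiple of $l$. Having measure at most $V$, it has an endpoint within distance $1$ of that point, and the perimeter exceeds $cV$. Otherwise every interval lies in a single period, and the perimeter is at least $cV$ by the definition of $c$. Hence
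\[
\Omega_i:=\bigcup_{j=1}^n(C+2l\,ij)
\]
is a minimizing sequence, and for it $\oN=n$.

Finally, $h(x)\ge(2e)^{1-N}e^{\theta\operatorname{dist}(x,2l\mathbb Z)}$. So every unit ball has measure at least
\[
(2e)^{1-N}\int_{-1}^1e^{\theta|x|}\de x\ge(2e)^{1-N}\,\frac{2\sinh\theta}\theta=:v_0 .
\]
With this value, $\sinh(\theta)V/v_0=\frac12(2e)^{N-1}(N-1)w_N\,n$. Multiplying the measure by a constant gives any prescribed $v_0$ and leaves $V/v_0$ unchanged.
\end{proof}

\begin{remark}\label{rem:collapsed}
Let $a_n$ be a sequence in $\{2^{-j}:j\ge1\}$ taking each value infinitely often, and let $h(x)=\sum_{n\ge1}a_n/\cosh(x-n^2)$. Then $h''\le h$, so $(\R,|\cdot|,h\de x)$ is $\CD(-1,2)$. As $n\to\infty$, the cell $[n^2-n,n^2+n]$ has measure $\pi a_n+o(1)$ and perimeter $o(1)$. The union of $i$ sufficiently remote cells with weights $2^{-1},\dots,2^{-i}$ is a minimizing sequence for $V=\pi$ with $\oN=\infty$. The union of $2^i$ sufficiently remote cells of weight $2^{-i}$ is a minimizing sequence with $\oN=0$ and $W=V=\pi$. So neither possibility can be removed from Theorem~\ref{thm:main}.
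\end{remark}

\section{The L\'evy--Gromov inequality on branching spaces}\label{sec:LG}

With Theorem~\ref{thm:HK} at hand, Gromov's original argument \cite[Appendix C]{Gro} applies to any compact $\CD(K,N)$ space. The right-hand side of \eqref{eq:LG} is the sharp bound found by Milman \cite{Mil} for weighted manifolds.

\begin{corollary}\label{cor:LG}
Let $(X,\sd,\m)$ be a $\CD(K,N)$ space with $\m(X)=1$ and $0<\operatorname{diam}X\le D<\infty$. For every $v\in(0,1)$,
\begin{equation}\label{eq:LG}
I_X(v)\ge\inf_{\substack{H\in\R,\ a,b>0\\a+b\le D}}\max\Big\{\frac v{\int_0^aJ_{-H}},\ \frac{1-v}{\int_0^bJ_H}\Big\}.
\end{equation}
In particular, let $K>0$, let $g$ be the probability density on $[0,\sD]$ proportional to $\sn^{N-1}$, and let $G(r)=\int_0^rg$. Then $I_X(v)\ge g(G^{-1}(v))$.
\end{corollary}

\begin{proof}
Replacing $v$ by $v'$ multiplies the right-hand side of \eqref{eq:LG} by a factor between $v'/v$ and $(1-v')/(1-v)$. So both sides are continuous, and by Theorem~\ref{thm:profile} we may assume that $H:=I_X'(v)$ exists. As $X$ is compact, Proposition~\ref{prop:stab}(1) gives an isoperimetric region $E$ of measure $v$. Let $a=\max\sd_{X\setminus E}$ and $b=\max\sd_E$, attained at $x$ and $y$. The open set $B_a(x)\cap B_b(y)$ is null, hence empty. Since $X$ is geodesic, $a+b\le D$. By \eqref{eq:HKvol},
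\[
v\le P(E)\int_0^aJ_{-H}\de t,\qquad1-v\le P(E)\int_0^bJ_H\de t,
\]
which proves \eqref{eq:LG}.

If $K>0$, write $H=(N-1)\sn'(r)/\sn(r)$ with $r\in(0,\sD)$. Then $J_{\pm H}(t)=g(r\pm t)/g(r)$, with $g$ extended by zero. Hence
\[
P(E)\ge\max\Big\{v\,\frac{g(r)}{G(r)},\ (1-v)\frac{g(r)}{1-G(r)}\Big\}.
\]
Since $g$ is log-concave, $g/G$ is nonincreasing and $g/(1-G)$ is nondecreasing. The maximum is therefore smallest when $G(r)=v$, where it equals $g(r)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABS} L.~Ambrosio, E.~Bru\`e, D.~Semola, \emph{Rigidity of the 1-Bakry--\'Emery inequality and sets of finite perimeter in RCD spaces}, Geom. Funct. Anal. 29 (2019).

\bibitem{ADG} L.~Ambrosio, S.~Di Marino, N.~Gigli, \emph{Perimeter as relaxed Minkowski content in metric measure spaces}, Nonlinear Anal. 153 (2017).

\bibitem{AH} L.~Ambrosio, S.~Honda, \emph{New stability results for sequences of metric measure spaces with uniform Ricci bounds from below}, in: Measure Theory in Non-Smooth Spaces, De Gruyter, 2017.

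\bibitem{AFP} G.~Antonelli, M.~Fogagnolo, M.~Pozzetta, \emph{The isoperimetric problem on Riemannian manifolds via Gromov--Hausdorff asymptotic analysis}, arXiv:2101.12711.

\bibitem{ANP} G.~Antonelli, S.~Nardulli, M.~Pozzetta, \emph{The isoperimetric problem via direct method in noncompact metric measure spaces with lower Ricci bounds}, ESAIM Control Optim. Calc. Var. 28 (2022); arXiv:2201.03525.

\bibitem{APP} G.~Antonelli, E.~Pasqualetto, M.~Pozzetta, \emph{Isoperimetric sets in spaces with lower bounds on the Ricci curvature}, Nonlinear Anal. 220 (2022).

\bibitem{APPS} G.~Antonelli, E.~Pasqualetto, M.~Pozzetta, D.~Semola, \emph{Sharp isoperimetric comparison on non-collapsed spaces with lower Ricci bounds}, Ann. Sci. \'Ec. Norm. Sup\'er. 58 (2025); arXiv:2201.04916.

\bibitem{APPV} G.~Antonelli, E.~Pasqualetto, M.~Pozzetta, I.~Y.~Violo, \emph{Topological regularity of isoperimetric sets in PI spaces having a deformation property}, arXiv:2303.01280.

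\bibitem{BP} C.~Bavard, P.~Pansu, \emph{Sur le volume minimal de $\R^2$}, Ann. Sci. \'Ec. Norm. Sup\'er. 19 (1986).

\bibitem{Bayle} V.~Bayle, \emph{A differential inequality for the isoperimetric profile}, Int. Math. Res. Not. (2004).

\bibitem{CC} L.~Caffarelli, A.~C\'ordoba, \emph{An elementary regularity theory of minimal surfaces}, Differential Integral Equations 6 (1993).

\bibitem{Cav} F.~Cavalletti, \emph{Monge problem in metric measure spaces with Riemannian curvature-dimension condition}, Nonlinear Anal. 99 (2014).

\bibitem{CMi} F.~Cavalletti, E.~Milman, \emph{The globalization theorem for the curvature-dimension condition}, Invent. Math. 226 (2021).

\bibitem{CM} F.~Cavalletti, A.~Mondino, \emph{Sharp and rigid isoperimetric inequalities in metric-measure spaces with lower Ricci curvature bounds}, Invent. Math. 208 (2017).

\bibitem{CM2} F.~Cavalletti, A.~Mondino, \emph{Isoperimetric inequalities for finite perimeter sets under lower Ricci curvature bounds}, Rend. Lincei Mat. Appl. 29 (2018).

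\bibitem{CL} M.~Cicalese, G.~P.~Leonardi, \emph{A selection principle for the sharp quantitative isoperimetric inequality}, Arch. Ration. Mech. Anal. 206 (2012).

\bibitem{Eke} I.~Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. 47 (1974).

\bibitem{GMS} N.~Gigli, A.~Mondino, G.~Savar\'e, \emph{Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows}, Proc. Lond. Math. Soc. 111 (2015).

\bibitem{Gro} M.~Gromov, \emph{Metric Structures for Riemannian and Non-Riemannian Spaces}, Birkh\"auser, 1999.

\bibitem{HK} E.~Heintze, H.~Karcher, \emph{A general comparison theorem with applications to volume estimates for submanifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 11 (1978).

\bibitem{Lions} P.-L.~Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case, part 1}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984).

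\bibitem{LV} J.~Lott, C.~Villani, \emph{Ricci curvature for metric-measure spaces via optimal transport}, Ann. of Math. 169 (2009).

\bibitem{Mil} E.~Milman, \emph{Sharp isoperimetric inequalities and model spaces for the curvature-dimension-diameter condition}, J. Eur. Math. Soc. 17 (2015).

\bibitem{Mir} M.~Miranda Jr., \emph{Functions of bounded variation on ``good'' metric spaces}, J. Math. Pures Appl. 82 (2003).

\bibitem{MS} A.~Mondino, D.~Semola, \emph{Weak Laplacian bounds and minimal boundaries in non-smooth spaces with Ricci curvature lower bounds}, arXiv:2107.12344.

\bibitem{Nar} S.~Nardulli, \emph{Generalized existence of isoperimetric regions in non-compact Riemannian manifolds and applications to the isoperimetric profile}, Asian J. Math. 18 (2014).

\bibitem{NRV} F.~Nobili, F.~Renzi, F.~Vitillaro, \emph{Mosco-convergence of Cheeger energies on varying spaces satisfying curvature dimension conditions}, arXiv:2511.13320.

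\bibitem{RR} M.~Ritor\'e, C.~Rosales, \emph{Existence and characterization of regions minimizing perimeter under a volume constraint inside Euclidean cones}, Trans. Amer. Math. Soc. 356 (2004).

\bibitem{Str} V.~Strassen, \emph{The existence of probability measures with given marginals}, Ann. Math. Statist. 36 (1965).

\bibitem{Sturm} K.-T.~Sturm, \emph{On the geometry of metric measure spaces. II}, Acta Math. 196 (2006).

\bibitem{Villani} C.~Villani, \emph{Optimal Transport: Old and New}, Springer, 2009.

\end{thebibliography}
\end{document}
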